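# Maximal and Hitchin representations dominate Fuchsian representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho$ be a maximal representation of a closed surface group in the group of an irreducible bounded symmetric domain, or a Hitchin representation in a split simple group. We show that either $\rho$ is Fuchsian up to a compact factor, or its length spectrum is uniformly larger than that of some hyperbolic metric. This was known for $\mathrm{PSL}_3(\mathbb R)$ and for hermitian groups of rank two.

*Keywords:* Shilov boundary, Maslov index, polydisc, maximal representation, Hitchin representation, length spectrum, Ptolemy inequality

*MSC:* 22E40, 32M15, 32G15, 57K20

## Introduction

Let $\Sigma$ be a closed oriented surface of genus at least two, $\Gamma$ its fundamental group and $\mathcal T$ its Teichmüller space. We view a point of $\mathcal T$ as a Fuchsian representation $j:\Gamma\to\mathrm{PSL}_2(\mathbb R)$, with length function $\ell_j$. Let $G$ be the group of an irreducible bounded symmetric domain of tube type, or a split simple group. It receives a distinguished homomorphism $\tau:\mathrm{PSL}_2(\mathbb R)\to G$, the diagonal one in the first case and the principal one in the second. The representations $\tau\circ j$ are the basic examples of *maximal* and of *Hitchin* representations. The question treated here is whether they are the shortest ones: does every maximal or Hitchin representation have a length spectrum at least as large as that of some $\tau\circ j$?

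Let $\lambda$ be the Jordan projection of $G$, $\langle\cdot,\cdot\rangle$ the Killing form, and $h=d\tau(\mathrm{diag}(1,-1))$. For $\rho:\Gamma\to G$ put

$$\ell_\rho(\gamma)=2\,\frac{\langle\lambda(\rho(\gamma)),h\rangle}{\langle h,h\rangle},\qquad L_\rho(\gamma)=2\,\frac{|\lambda(\rho(\gamma))|}{|h|}.$$

Then $L_\rho$ is the translation length in the symmetric space of $G$, suitably scaled. We have $L_\rho\ge\ell_\rho$, and both equal $\ell_j$ for $\rho=\tau\circ j$. Table 1 gives $\ell_\rho$ in terms of the logarithms $\lambda_1\ge\lambda_2\ge\dots$ of the moduli of the eigenvalues in the standard representation.

*Table 1.*

| $G$ | $\rho$ | $\ell_\rho$ |
|---|---|---|
| $\mathrm{PSL}_n(\mathbb R)$ | Hitchin | $\frac{6}{n(n^2-1)}\sum_{i<k}(\lambda_i-\lambda_k)$ |
| $\mathrm{PSp}_{2r}(\mathbb R)$, $\mathrm{PU}_{r,r}(\mathbb C)$ | maximal | $\frac2r(\lambda_1+\dots+\lambda_r)$ |
| $\mathrm{SO}_{2,n}(\mathbb R)_0$ | maximal | $\lambda_1$ |

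Our main result (Theorem V.1) answers the question affirmatively in every rank, exceptional groups included. If $\rho$ is maximal or Hitchin, and is not of the form $\tau\circ j$ up to conjugation and a compact factor, then there are $j\in\mathcal T$ and $\kappa>1$ with

$$L_\rho\ \ge\ \ell_\rho\ \ge\ \kappa\,\ell_j .$$

Moreover, for each pants decomposition there is a $j$ with $\ell_j\le\ell_\rho$ on $\Gamma$ and with equality on the curves of the decomposition.

The strict inequality was known in two cases, both of rank two. Tholozan [To17] proved it for $\mathrm{PSL}_3(\mathbb R)$ using affine spheres. Collier, Tholozan and Toulisse [CTT19] proved it for hermitian groups of rank two using maximal surfaces. Lee and Zhang had conjectured such a domination for $\mathrm{PSL}_n(\mathbb R)$ and the length $\lambda_1-\lambda_n$, but Labourie showed that this fails for $n\ge4$ (see [LZ17], [To17]). The length $\ell_\rho$ is proportional to $\lambda_1-\lambda_n$ only for $n\le3$.

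In higher rank, several statements pointing towards domination have been obtained by other methods. These include entropy bounds ([PS17], [PSW23], [Ya26]), collar lemmas ([LZ17], [BP17], [BGLPW24]) and a lower bound for the energy density of harmonic maps ([Li19]). To our knowledge, domination itself was open in rank at least three, even for $L_\rho$.

Our starting point is the method of Clerc and Neeb [CN06]. They move an arbitrary triple of the Shilov boundary into the torus bounding a polydisc, where its invariants can be read off one circle at a time. The same can be done for the quadruples on the boundary curve of a maximal representation. On each circle Ptolemy's relation holds, and the geometric mean over the circles satisfies a Ptolemy *inequality*. For Lagrangians this is Minkowski's determinant inequality. For a split group we prove the corresponding inequality by a convexity argument, in which Lusztig's parameters replace the coordinates of the polydisc. We then show that the inequality alone forces domination.

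Some of the tools are borrowed. Our kernels are the cross ratios of [La07] and [HS12], written like Penner's $\lambda$-lengths [Pe87]. The convexity of the logarithm of a polynomial with positive coefficients is used as in [Ki61]. Replacing a representation by a Fuchsian one along a lamination is an idea of Thurston [Th86]. It was used in [GKW15] and [GS23] to obtain dominations in the opposite direction.

The paper is organized as follows. Section I sets up the two cases in a common notation. The Ptolemy inequality and its case of equality are proved in Section II. Sections III and IV involve no Lie theory: they construct a hyperbolic metric below any kernel satisfying the inequality, and study when it can be made strictly smaller. Section V contains the main theorem and some consequences. An appendix collects the facts on total positivity that we need.

## I. Positive tuples and their kernel

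**I.1. The two settings.** Throughout, $G$ is a group of one of the following two kinds.

**(T)** $G=\mathrm{Aut}(\mathcal D)_0$, where $\mathcal D\cong E+i\Omega$ is an irreducible domain of tube type and rank $r$. Here $E$ is a simple euclidean Jordan algebra with unit $e$ and open cone $\Omega$ (see [FK94]). The homomorphism $\tau$ is the action $z\mapsto(az+be)(cz+de)^{-1}$. We identify $E$ with the group of real translations and with its Lie algebra.

**(S)** $G$ is the group of real points of an adjoint split simple group, with Chevalley generators $e_i$. We put $e=\sum_ie_i$, and $\tau$ is the principal homomorphism.

In both cases

$$h=d\tau\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad e=d\tau\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad w:=\tau\begin{pmatrix}0&-1\\1&0\end{pmatrix}=w^{-1}.$$

We take $h$ in the closed positive Weyl chamber. Let $\mathfrak u$ be the sum of the eigenspaces of $\mathrm{ad}\,h$ with positive eigenvalue. Put $U=\exp\mathfrak u$, let $L$ be the centralizer of $h$, and put $P=LU$. The manifold $\mathcal F=G/P$ is the Shilov boundary in case (T) and the full flag manifold in case (S).

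Write $\infty=P$ and $0=wP$. The group $U$ acts simply transitively on the set of points transversal to $\infty$. For $a>0$ let $\delta_a$ be conjugation by $\exp(\frac12(\log a)h)$, so that $\delta_a(\exp e)=\exp(ae)$. The centralizer $Z$ of the image of $\tau$ is compact in case (T) and trivial in case (S).

**I.2. Positive tuples.** Let $U_+\subset U$ be the cone $\Omega$ in case (T), and Lusztig's totally positive semigroup in case (S) (see the appendix). A tuple in $\mathcal F$ is *positive* if it is a $G$-translate of

$$(\infty,\ 0,\ u_1\cdot0,\ u_1u_2\cdot0,\ \dots,\ u_1\cdots u_k\cdot 0),\qquad u_1,\dots,u_k\in U_+ .$$

In case (T) we fix the sign of the Maslov index so that $(\infty,0,e)$ has index $r$. The triples of index $r$ form a single orbit ([CN06, Th. V.4]), and $(\infty,x,y)$ has index $r$ exactly when $y-x\in\Omega$ ([CØ01]). So a tuple is positive if and only if all its ordered subtriples have index $r$.

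We denote by $\partial\Gamma$ the circle at infinity of $\Gamma$, and by $\gamma^+$ and $\gamma^-$ the attracting and repelling fixed points of $\gamma\ne1$. The following is all we use about the representations.

**Theorem I.3.** ([BILW05], [BIW10], [GLW21] in case (T); [La06], [FG06] in case (S)) *Let $\rho:\Gamma\to G$ be maximal in case (T), or Hitchin in case (S). Then there is a continuous equivariant map $\xi:\partial\Gamma\to\mathcal F$ which sends positively ordered tuples to positive tuples. For $\gamma\ne1$, the point $\xi(\gamma^+)$ is the attracting fixed point of $\rho(\gamma)$.*

**I.4. The kernel.** Let $\chi:P\to\mathbb R_{>0}$ be the character which is trivial on $U$ and whose differential on the Lie algebra of $L$ is $\langle\cdot,h\rangle/\langle h,h\rangle$. Since $\mathrm{Ad}(w)h=-h$, we have $\chi(wlw)=\chi(l)^{-1}$ for $l\in L$. Hence

$$\Phi(p_1wp_2):=\chi(p_1)^{-1}\chi(p_2)$$

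is a well-defined smooth function on the open cell $PwP$, and $\Phi(g^{-1})=\Phi(g)$.

The space $\widehat{\mathcal F}=G/\ker\chi$ is a principal $\mathbb R_{>0}$-bundle over $\mathcal F$. On pairs lying over transversal points we define

$$K(g_1\ker\chi,\ g_2\ker\chi)=\Phi(g_1^{-1}g_2).$$

This function is positive, symmetric, $G$-invariant, and homogeneous of degree one in each variable. For $G=\mathrm{PSL}_2(\mathbb R)$ we get $\widehat{\mathcal F}=(\mathbb R^2\setminus0)/\pm1$ and $K=|\det|$.

Put $\nu(u)=\Phi(wuw)$ for $u\in U$, whenever this is defined. Lift $\infty$ to $\ker\chi$ and $u\cdot0$ to $uw\ker\chi$. For these lifts

$$K(\infty,u\cdot0)=1,\qquad K(u\cdot0,\ uv\cdot0)=\nu(v). \tag{1.1}$$

From the definition, and a computation in $\mathrm{PSL}_2(\mathbb R)$, we obtain for $l\in L$ and $t>0$

$$\nu(lul^{-1})=\chi(l)^2\nu(u),\qquad \nu(\delta_a u)=a\,\nu(u),\qquad \nu(\exp te)=t. \tag{1.2}$$

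Suppose that $g\in P$ has $\infty$ as an attracting fixed point. Then the hyperbolic part of its Levi component is conjugate in $L$ to $\exp\lambda(g)$. Therefore $g$ acts on the fibre over $\infty$ by the scalar

$$\chi(g)=\exp\big(\langle\lambda(g),h\rangle/\langle h,h\rangle\big). \tag{1.3}$$

We call *circles* the $G$-translates of $C_0=\tau(\mathrm{PSL}_2(\mathbb R))\cdot\infty$.

**Lemma I.5.** *Three distinct points of $\mathcal F$ lie on at most one circle. The elements of $G$ which preserve $C_0$ and its orientation form the group $\tau(\mathrm{PSL}_2(\mathbb R))\times Z$.*

**Proof.** Let $g\in G$ map three distinct points of $C_0$ into $C_0$. In case (T) it preserves their orientation, because the Maslov index of a triple in $C_0$ is $\pm r$ according to the orientation. In case (S), $\tau$ extends to $\mathrm{PGL}_2(\mathbb R)$, which is $3$-transitive on $C_0$.

So after multiplying $g$ on both sides by elements in the image of $\tau$, we may assume that it fixes $\infty$, $0$ and $\exp(e)\cdot0$. Then $g\in L$ and $\mathrm{Ad}(g)e=e$. An $\mathfrak{sl}_2$-triple is determined by $h$ and $e$, so $g\in Z$. In particular $gC_0=C_0$, and both assertions follow. ∎

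## II. The Ptolemy inequality

The first lemma puts a positive quadruple of the Shilov boundary into the torus of a polydisc. It is the step taken from [CN06].

**Lemma II.1.** *In case (T), let $u,v\in\Omega$. There are $l\in L$, a Jordan frame $(c_1,\dots,c_r)$ and numbers $\mu_k>0$ with $lu=e$ and $lv=\sum_k\mu_kc_k$. Moreover*

$$\nu\Big(\sum_k\mu_kc_k\Big)=(\mu_1\cdots\mu_r)^{1/r}.$$

**Proof.** The group $L$ is transitive on $\Omega$, so we can arrange $lu=e$. The spectral theorem, applied to $lv$, gives the frame.

The frame defines a polydisc whose factors have generators $h_1,\dots,h_r$ in place of $h$. These are orthogonal and of equal length, and $h=\sum h_k$. The element $l'=\exp(\frac12\sum_k(\log\mu_k)h_k)$ sends $e$ to $\sum\mu_kc_k$, and $\chi(l')^2=(\prod\mu_k)^{1/r}$. Now apply (1.2). ∎

In case (S) we need to know the derivative of $\nu$ along $C_0$. Let $\mathfrak s$ be the image of $d\tau$, and $\mathfrak s^\perp$ its orthogonal complement for the Killing form. Both are invariant under the image of $\tau$, so

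$$\mathfrak u=\mathbb Re\oplus(\mathfrak u\cap\mathfrak s^\perp).$$

Let $\theta(X)$ be the coefficient of $e$ in $X\in\mathfrak u$. This linear form is invariant under $\mathrm{Ad}(\exp te)$.

**Lemma II.2.** *For $t>0$ and $X\in\mathfrak u$,*

$$\frac d{d\varepsilon}\Big|_{\varepsilon=0}\log\nu\big(\exp(te)\exp(\varepsilon X)\big)=\frac{\theta(X)}t .$$

**Proof.** For $X=e$ this follows from (1.2). Let $X\in\mathfrak u\cap\mathfrak s^\perp$. The Bruhat decomposition of $\mathrm{PSL}_2(\mathbb R)$ gives $w\exp(te)w=p_1wp_2$, with $p_1,p_2\in P$ in the image of $\tau$. Put $Y=\mathrm{Ad}(p_2w)X\in\mathfrak s^\perp$. Then

$$\nu\big(\exp(te)\exp(\varepsilon X)\big)=\chi(p_1)^{-1}\chi(p_2)\,\Phi(w\exp\varepsilon Y).$$

Write $Y=Y_-+Y_0+Y_+$ according to the sign of the eigenvalues of $\mathrm{ad}\,h$. To first order in $\varepsilon$,

$$w\exp\varepsilon Y=\exp(\varepsilon\,\mathrm{Ad}(w)Y_-)\;w\;\exp(\varepsilon Y_0)\exp(\varepsilon Y_+),$$

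and the two outer factors lie in $U$. The derivative is therefore $\langle Y_0,h\rangle/\langle h,h\rangle=\langle Y,h\rangle/\langle h,h\rangle=0$. ∎

This is the point where it matters that $\chi$ is dual to $h$.

**Theorem II.3.** *For $u,v\in U_+$ we have*

$$\nu(uv)\ge\nu(u)+\nu(v).$$

*If equality holds, then $v=\delta_a(u)$ with $a=\nu(v)/\nu(u)$.*

**Proof.** **Case (T).** By (1.2) and Lemma II.1 we may assume that $u=e$ and $v=\sum\mu_kc_k$. The inequality between the geometric and the arithmetic mean gives

$$\frac{\nu(u)+\nu(v)}{\nu(u+v)}=\prod_k\Big(\frac1{1+\mu_k}\Big)^{1/r}+\prod_k\Big(\frac{\mu_k}{1+\mu_k}\Big)^{1/r}\le1 .$$

Equality forces all the $\mu_k$ to coincide.

**Case (S).** We use the notation of the appendix. Fix a reduced word $(i_1,\dots,i_m)$ for the longest element of the Weyl group, and put

$$u(s)=x_{i_1}(\exp s_1)\cdots x_{i_m}(\exp s_m),\qquad s\in\mathbb R^m .$$

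By Lemma A.1 and (A3), the function $\log\nu(u(s))$ is affine in $s$.

Let $p=\nu(u)$ and $q=\nu(v)$. Write $\exp(pe)=u(s)$ and $\exp(qe)=u(s')$. Then $s'_k=s_k+\log(q/p)$ for all $k$. Write also $u=u(s+y)$ and $v=u(s'+y')$, and consider

$$u_t=u(s+ty),\qquad v_t=u(s'+ty'),\qquad F(t)=\log\nu(u_tv_t).$$

By (A2), each $\Delta_i(u_tv_t)$ is a sum of exponentials in $t$ with positive coefficients, so its logarithm is convex. By Lemma A.1, $F$ is convex.

Let $X,Y\in\mathfrak u$ be the derivatives at $t=0$ of $u_0^{-1}u_t$ and $v_0^{-1}v_t$. The affine function $\log\nu(u_t)$ takes the value $\log p$ at $t=0$ and at $t=1$, so it is constant. Lemma II.2 gives $\theta(X)=0$. In the same way $\theta(Y)=0$. To first order,

$$u_tv_t=\exp\big((p+q)e\big)\,\exp\big(t(\mathrm{Ad}(\exp(-qe))X+Y)\big).$$

So Lemma II.2 also gives $F'(0)=0$. Hence $F(1)\ge F(0)=\log(p+q)$, which is the inequality.

Suppose that equality holds. Then $F$ is constant on $[0,1]$, so each $\log\Delta_i(u_tv_t)$ is affine there. This means that all monomials of the polynomial

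$$\Delta_i\big(x_{i_1}(t_1)\cdots x_{i_m}(t_m)\,x_{i_1}(t'_1)\cdots x_{i_m}(t'_m)\big)$$

have the same weight, when $t_k$ has weight $y_k$ and $t'_k$ has weight $y'_k$. Fix $k$, and set $t_{k+1},\dots,t_m$ and $t'_1,\dots,t'_{k-1}$ equal to zero. By (A3), what remains is a monomial in the other variables times $(t_k+t'_k)^{b_{ik}}$. We can choose $i$ with $b_{ik}>0$, and we get $y_k=y'_k$. Thus $y=y'$, that is, $v=\delta_{q/p}(u)$. ∎

**Corollary II.4.** *(a) For any lifts of a positive quadruple $(a,b,c,d)$,*

$$K(a,c)K(b,d)\ \ge\ K(a,b)K(c,d)+K(b,c)K(a,d). \tag{2.1}$$

*(b) If equality holds for all quadruples in a positive $5$-tuple, then the five points lie on a circle.*

**Proof.** By homogeneity, (2.1) does not depend on the lifts. By (1.1), it is Theorem II.3 for the quadruple $(\infty,0,u\cdot0,uv\cdot0)$.

For (b), let the $5$-tuple be given by $u_1,u_2,u_3\in U_+$, and put $a_k=\nu(u_k)$. Equality holds in Theorem II.3 for the pairs $(u_1,u_2)$, $(u_2,u_3)$ and $(u_1u_2,u_3)$. So there is a $u\in U_+$ with $u_k=\delta_{a_k}(u)$ and

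$$\delta_{a_1}(u)\,\delta_{a_2}(u)=\delta_{a_1+a_2}(u).$$

Write $\log u=\sum_{n\ge1}X_n$ with $[h,X_n]=2nX_n$. Suppose that $X_n\neq0$ for some $n\ge2$, and take the least such $n$. In degree $n$, the brackets in the Baker–Campbell–Hausdorff formula involve only $X_1$, so they vanish. We obtain $(a_1^n+a_2^n)X_n=(a_1+a_2)^nX_n$, which is absurd.

Hence $u=\exp X_1$. The element $X_1$ lies in $\Omega$ in case (T), and is a combination of the $e_i$ with positive coefficients in case (S). In both cases $X_1=\mathrm{Ad}(l)e$ for some $l\in L$, and the five points lie on $lC_0$. ∎

**Remark II.5.** For $\mathrm{PSL}_n(\mathbb R)$ there is again a torus behind (2.1). Take a positive quadruple of flags $F_0,\dots,F_3$ and integers $n_0,\dots,n_3\geq0$ with sum $n-2$. The flags induce four cyclically ordered lines in the plane $\mathbb R^n/\sum_kF_k^{n_k}$ (see [FG06]). This gives $n(n^2-1)/6$ quadruples on circles. After division by its left-hand side, each term of (2.1) is the geometric mean of the corresponding terms for these circles. We shall not use this description.

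## III. Ptolemy kernels and hyperbolic metrics

**Definition III.1.** A *Ptolemy kernel* consists of the following data.

1. A principal $\mathbb R_{>0}$-bundle over $\partial\Gamma$, with an action of $\Gamma$ by bundle automorphisms covering the action on $\partial\Gamma$.
2. A continuous, positive, symmetric and $\Gamma$-invariant function $K$ on pairs lying over distinct points. It is homogeneous of degree one in each variable and satisfies (2.1) for all cyclically ordered quadruples.

We put $K=0$ on pairs in the same fibre. In homogeneous relations we use the same letter for a point of $\partial\Gamma$ and for a lift of it.

The *length* $\ell(\gamma)$ of $\gamma\ne1$ is defined by the condition that $\gamma$ acts on the fibre over $\gamma^+$ by the scalar $\exp(\ell(\gamma)/2)$. As $K(\gamma^+,\gamma^-)$ is invariant, $\gamma$ acts on the fibre over $\gamma^-$ by the inverse scalar.

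**Example III.2.** (a) A point $j\in\mathcal T$ identifies $\partial\Gamma$ with $\mathbb P^1(\mathbb R)$ and defines the kernel $K_j=|\det|$. Its length function is $\ell_j$, and (2.1) is an equality for $K_j$.

(b) Let $\rho$ and $\xi$ be as in Theorem I.3. By Corollary II.4, the pull-back of $(\widehat{\mathcal F},K)$ under $\xi$ is a Ptolemy kernel. By (1.3), its length function is $\ell_\rho$.

For the rest of this section and in the next one, $K$ is an arbitrary Ptolemy kernel.

**Lemma III.3.** *Let $\gamma\ne1$. Then $\ell(\gamma)>0$, and for $p,q$ different from $\gamma^\pm$,*

$$\lim_{n\to+\infty}\frac1n\log K(p,\gamma^nq)=\frac{\ell(\gamma)}2 .$$

**Proof.** We have $K(\gamma^\mp,\gamma^nq)=\exp(\pm n\ell(\gamma)/2)\,K(\gamma^\mp,q)$. With this, (2.1) for $(\gamma^-,q,\gamma q,\gamma^+)$ gives $\exp(\ell(\gamma)/2)>\exp(-\ell(\gamma)/2)$. The quotient $K(p,\cdot)/K(\gamma^-,\cdot)$ is a continuous positive function on $\partial\Gamma$ near $\gamma^+$. Since $\gamma^nq\to\gamma^+$, the limit follows. ∎

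**III.4. A lamination.** Fix a pants decomposition $\mathcal P$ of $\Sigma$ and orient its curves. We describe a standard lamination ([Th86]) with the help of an auxiliary hyperbolic metric. Its combinatorics does not depend on the metric.

The lifts of the curves of $\mathcal P$ to the universal cover are called *walls*. A wall $c$ runs from $c^-$ to $c^+$, and distinct walls have no common endpoint. Let $W$ be the set of all endpoints of walls. The components of the complement of the walls are called *pieces*.

In each pair of pants, join every two boundary components by a simple geodesic which spirals towards them in the direction of their orientation. These three geodesics cut the pair of pants into two ideal triangles. Their lifts are called *edges*. Walls and edges together are the *leaves*. No two leaves cross.

The edges in a piece $\Pi$ triangulate it, with vertex set

$$V(\Pi)=\{c^+: c\text{ is a wall bounding }\Pi\}.$$

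The stabilizer $\Gamma_\Pi$ has three orbits in $V(\Pi)$. It has three orbits of edges, one for each pair of vertex orbits. For a wall $c$ of $\Pi$, the edges of $\Pi$ ending at $c^+$ form a sequence $(c^+,s_n)_{n\in\mathbb Z}$, with $s_n\to c^-$ as $n\to+\infty$.

The triangles of a piece are arranged in a tree, and so are the pieces. Hence two points of $V(\Pi)$ are separated by finitely many edges, and two points of $W$ by finitely many walls.

**Lemma III.5.** *There are $j\in\mathcal T$ with $\ell_j=\ell$ on $\mathcal P$, and a $\Gamma$-equivariant identification over $W$ of the bundles of $K$ and $K_j$, commuting with scalars, such that*

$$K(x,y)=K_j(x,y)\qquad\text{for every leaf }(x,y).$$

**Proof.** By Lemma III.3 we can use the numbers $\ell(\gamma)$, $\gamma\in\mathcal P$, as Fenchel–Nielsen lengths. Let $j$ have these lengths and, for the moment, arbitrary twists.

Let $\Pi$ be a piece. The stabilizer of a point of $V(\Pi)$ acts by the same scalars on the fibres of the two bundles. So there exist $\Gamma_\Pi$-equivariant identifications over $V(\Pi)$, and they depend on three positive factors $t_1,t_2,t_3$, one for each orbit. The condition $K=K_j$ on the edges of $\Pi$ prescribes the products $t_1t_2$, $t_2t_3$ and $t_3t_1$. It therefore holds for exactly one identification $\varphi_\Pi$. By uniqueness, the family $(\varphi_\Pi)$ is $\Gamma$-equivariant.

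A point $c^+$ belongs to exactly two vertex sets, those of the pieces $\Pi$ and $\Pi'$ on the left and on the right of $c$. Over $c^+$ we have $\varphi_{\Pi'}=m_c\,\varphi_\Pi$ for some $m_c>0$, which depends only on the image of $c$ in $\mathcal P$.

Now twist by $t$ along this curve. Up to an overall conjugation, the restriction of $j$ to $\Gamma_\Pi$ is unchanged, and its restriction to $\Gamma_{\Pi'}$ is conjugated by the translation of signed length $t$ along $c$. By uniqueness, $\varphi_{\Pi'}$ gets composed with this translation. So $m_c$ is multiplied by $\exp(\pm t/2)$, with a fixed sign. A twist along another curve of $\mathcal P$ conjugates both restrictions by the same element and does not change $m_c$.

We can therefore choose the twists so that all $m_c$ equal $1$. This defines the identification over the points $c^+$. Over $c^-$ we define it by the condition $K(c^+,c^-)=K_j(c^+,c^-)$. ∎

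**Theorem III.6.** *With $j$ and the identification of Lemma III.5, we have $K_j\le K$ on $W\times W$. Consequently $\ell_j(\gamma)\le\ell(\gamma)$ for all $\gamma\in\Gamma$.*

**Proof.** Suppose that a leaf $(x,y)$ separates two points $p,q\in W$. Choose lifts with $K(x,y)=K_j(x,y)=1$. Then

$$K(p,q)\ \ge\ K(p,x)K(y,q)+K(p,y)K(x,q), \tag{3.1}$$

and equality holds for $K_j$. So the inequality $K_j\le K$ for the four pairs on the right implies it for $(p,q)$. Since leaves do not cross, a leaf separating one of these four pairs also separates $p$ from $q$. The leaf $(x,y)$ itself separates none of them.

**Case 1:** $p,q\in V(\Pi)$. If no edge separates $p$ from $q$, then $(p,q)$ is an edge and $K=K_j$ on it. The general case follows from (3.1), by induction on the number of separating edges.

**Case 2:** $p$ and $q$ are endpoints of walls of $\Pi$. Suppose that $q=c^-$, and let $(c^+,s_n)$ be the edges of $\Pi$ at $c^+$. Choose lifts with $K(c^+,s_n)=K(c^+,c^-)=1$. As these pairs are leaves, the same normalization holds for $K_j$. Hence the lifts $s_n$ converge to the lift $c^-$ in both bundles. For $p\in V(\Pi)$, the inequality of Case 1 passes to the limit. A second passage to the limit, in $p$, treats the remaining pairs.

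**Case 3:** $p,q\in W$ are arbitrary. If no wall separates them, we are in Case 2. The general case follows from (3.1), by induction on the number of separating walls.

Finally, let $\gamma\ne1$ and choose $p\in W$ different from $\gamma^\pm$. The identification is equivariant, so $K_j(p,\gamma^np)\le K(p,\gamma^np)$ for all $n$. Lemma III.3 gives $\ell_j(\gamma)\le\ell(\gamma)$. ∎

## IV. Equality and strict inequality

We keep $\mathcal P$, $j$ and the identification of Section III. For a wall $c$, let $\mathrm{Fan}(c)$ consist of $c^+$ and the other endpoints of all leaves ending at $c^+$, on both sides of $c$.

**Proposition IV.1.** *Suppose that $\ell(\gamma)=\ell_j(\gamma)$ for some $\gamma$ whose axis crosses the wall $c$. Then $K=K_j$ on $\mathrm{Fan}(c)\times\mathrm{Fan}(c)$. In particular, (2.1) is an equality for all quadruples in $\mathrm{Fan}(c)$.*

**Proof.** The leaves crossing the axis of $\gamma$ are linearly ordered along it. For such a leaf $g$, let $g_1$ and $g_2$ be lifts of its left and right endpoints with $K(g_1,g_2)=1$. For $g<g'$ define a $2\times2$ matrix by

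$$M(g,g')_{ik}=K(g_i,\ g'_{3-k}),$$

and define $M_j(g,g')$ in the same way from $K_j$. Theorem III.6 gives $M\ge M_j$ entrywise. For $g<g'<g''$, (3.1) gives

$$M(g,g'')\ \ge\ M(g,g')\,M(g',g''), \tag{4.1}$$

with equality for $M_j$. Here we use that (3.1) is a trivial equality when $p$ or $q$ is an endpoint of the leaf.

The edges at $c^+$ accumulate to $c$ from both sides. So we can choose edges $g=(c^+,s)$ and $g'=(c^+,s')$ on opposite sides of $c$, both crossing the axis, with $g<g'$. We claim that $K(s,s')=K_j(s,s')$.

Choose $\beta=\gamma^n$ with $n$ so large that $\beta g>g'$, and that $\beta g$ shares no endpoint with $g$ or $g'$. On the leaves $\beta^kg$ use the lifts transported from $g$. Put $A=M(g,\beta g)$ and $A_j=M_j(g,\beta g)$. The matrices $A_j$ and $M_j(g',\beta g)$ have positive entries.

If the claim fails, then $M(g,g')\ne M_j(g,g')$, and (4.1) gives $A\ge A_j$ and $A\ne A_j$. By the Perron–Frobenius theorem, the spectral radius of $A$ is then strictly larger than that of $A_j$. But (4.1) also gives

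$$M(g,\beta^kg)\ge A^k,\qquad M_j(g,\beta^kg)=A_j^k .$$

By Lemma III.3 we get $\ell(\gamma)>\ell_j(\gamma)$, contrary to the hypothesis. This proves the claim.

Now normalize the lifts of the points $x\neq c^+$ of $\mathrm{Fan}(c)$ by $K(c^+,x)=K_j(c^+,x)=1$. Then (2.1) says that $K$ is superadditive along the line $\partial\Gamma\setminus\{c^+\}$, while $K_j$ is additive. If $s,x,y,s'$ are points of the fan in this order, then

$$K(s,s')\ge K(s,x)+K(x,y)+K(y,s')\ge K_j(s,x)+K_j(x,y)+K_j(y,s')=K_j(s,s').$$

By the claim, $K(x,y)=K_j(x,y)$. Any two points of $\mathrm{Fan}(c)\setminus\{c^+\}$ can be moved between $s$ and $s'$ by the stabilizer of $c$, so the proposition follows. ∎

**Lemma IV.2.** *Let $j_0\ne j_1$ be points of $\mathcal T$. There are $j\in\mathcal T$ and $\kappa>1$ with*

$$\kappa\,\ell_j\le\tfrac12(\ell_{j_0}+\ell_{j_1})\quad\text{on }\Gamma .$$

**Proof.** By [Wp87], the two points are joined by a Weil–Petersson geodesic $(j_t)_{0\le t\le1}$. Let $q_t\neq0$ be the quadratic differential representing its tangent vector, and let $\gamma$ be any closed curve. Wolf's formula [Wf12, Th. 1.1] writes the second derivative of $f(t)=\ell_{j_t}(\gamma)$ as a nonnegative term plus the integral, over the geodesic $\gamma$, of

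$$\psi_t=-2(\Delta-2)^{-1}\|q_t\|^2 .$$

Here $\Delta$ is the Laplacian and $\|\cdot\|$ the pointwise norm for the metric $j_t$. By the maximum principle $\psi_t>0$. By compactness of $[0,1]\times\Sigma$ we have $\psi_t\ge b^2$ for some $b>0$ independent of $\gamma$. Thus $f''\ge b^2f$.

The even function $f(\frac12+t)+f(\frac12-t)$ satisfies the same differential inequality, so it is at least $2f(\frac12)\cosh(bt)$. Take $j=j_{1/2}$ and $\kappa=\cosh(b/2)$. ∎

## V. The domination theorem

Call $\rho:\Gamma\to G$ *Fuchsian* if it is conjugate to $\gamma\mapsto\tau(j(\gamma))\zeta(\gamma)$, where $j:\Gamma\to\mathrm{PSL}_2(\mathbb R)$ is discrete and faithful and $\zeta:\Gamma\to Z$ is a homomorphism. In that case $L_\rho=\ell_\rho=\ell_j$.

**Theorem V.1.** *Let $\rho:\Gamma\to G$ be maximal in case (T), or Hitchin in case (S).*

*(a) For every pants decomposition $\mathcal P$ of $\Sigma$ there is a $j\in\mathcal T$ with $\ell_j\le\ell_\rho$ on $\Gamma$ and $\ell_j=\ell_\rho$ on $\mathcal P$.*

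*(b) If $\rho$ is not Fuchsian, there are $j\in\mathcal T$ and $\kappa>1$ such that*

$$L_\rho(\gamma)\ \ge\ \ell_\rho(\gamma)\ \ge\ \kappa\,\ell_j(\gamma)\qquad\text{for all }\gamma\in\Gamma .$$

**Proof.** Part (a) is Theorem III.6 for the kernel of Example III.2(b).

For (b), the inequality $L_\rho\ge\ell_\rho$ is the Cauchy–Schwarz inequality. By (a), the set $\{j\in\mathcal T:\ell_j\le\ell_\rho\}$ is not empty. If it contains two points, Lemma IV.2 gives the conclusion. So we assume that it consists of one point $j$, and we show that $\rho$ is Fuchsian.

Every essential simple closed curve belongs to a pants decomposition. Hence (a) gives $\ell_j=\ell_\rho$ on all simple closed curves. Fix an oriented pants decomposition. Every wall $c$ is crossed by a lift of a simple closed geodesic, so Proposition IV.1 applies to it. By Corollary II.4(b) and Lemma I.5, the set $\xi(\mathrm{Fan}(c))$ lies on a single circle $C_c$.

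Suppose that $c^+$ and $c'^+$ are joined by an edge. The three vertices of a triangle adjacent to this edge belong to both fans, so $C_c=C_{c'}$. The graph formed by the edges is connected, because each piece is triangulated and adjacent pieces share a vertex. So all the circles $C_c$ coincide, and after conjugating $\rho$ we may assume that they equal $C_0$.

The points $c^+$ are dense in $\partial\Gamma$. Hence $\xi$ maps $\partial\Gamma$ into $C_0$, and being continuous and injective, it is a homeomorphism onto $C_0$. It follows that $\rho(\Gamma)$ preserves $C_0$ and its orientation. By Lemma I.5 we have $\rho=(\tau\circ j')\,\zeta$ for homomorphisms $j':\Gamma\to\mathrm{PSL}_2(\mathbb R)$ and $\zeta:\Gamma\to Z$. The action of $j'$ on the projective line is topologically conjugate to the action of $\Gamma$ on $\partial\Gamma$, so $j'$ is discrete and faithful. ∎

**Remark V.2.** Let $\mathcal D$ be irreducible but not of tube type. A maximal representation in $\mathrm{Aut}(\mathcal D)_0$ preserves a maximal subdomain of tube type ([BIW10]). The stabilizer of this subdomain is connected, and acts on it with compact kernel. The induced representation is maximal and has the same length functions. So Theorem V.1 covers all irreducible bounded symmetric domains.

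**Corollary V.3.** *Let $\rho$ be as in Theorem V.1.*

*(a) If $\alpha$ is a simple closed curve and $\beta$ is a closed curve which intersects it essentially, then*

$$\sinh\big(\tfrac12\ell_\rho(\alpha)\big)\,\sinh\big(\tfrac12\ell_\rho(\beta)\big)>1 .$$

*(b) The exponential growth rate of the number of conjugacy classes with $\ell_\rho(\gamma)\le T$ is at most $1$, with equality only if $\rho$ is Fuchsian. The same holds for $L_\rho$.*

*(c) If there is a $j'\in\mathcal T$ with $\ell_\rho\le\ell_{j'}$ on all simple closed curves, then $\rho$ is Fuchsian.*

**Proof.** Part (a) follows from Theorem V.1(a) and the hyperbolic collar lemma ([Bu92, Ch. 4]). The growth rate of every $\ell_j$ is $1$, so (b) follows from Theorem V.1(b). If $\rho$ were not Fuchsian in (c), we would have $\kappa\ell_j\le\ell_{j'}$ on all simple closed curves, with $\kappa>1$. This is impossible by [Th86]. ∎

Part (a) is the hyperbolic collar lemma with its optimal constant. For Hitchin representations, (b) gives a new proof of an entropy rigidity theorem of Potrie and Sambarino [PS17].

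**Remark V.4.** We have not treated the other positive representations of [GLW21], in the groups $\mathrm{SO}_{p,q}(\mathbb R)$ and in the quaternionic exceptional groups. Sections III and IV apply to any Ptolemy kernel. What is missing for those groups is the analogue of Theorem II.3.

## Appendix: Totally positive unipotent elements

We consider case (S). Let $\alpha_i$ be the simple roots, $\omega_i$ the fundamental weights, $\sigma_i$ the simple reflections, $w_0$ the longest element of the Weyl group and $m$ its length. Put $x_i(t)=\exp(te_i)$.

We identify $U$ with its lift to the simply connected group, and write $\Delta_i$ for the generalized minor $\Delta_{\omega_i,w_0\omega_i}$. Up to a constant factor, $\Delta_i(u)$ is the coefficient of the highest weight vector in $u\,v_i^-$, where $v_i^-$ is a lowest weight vector of the $i$-th fundamental representation. For $\mathrm{SL}_n(\mathbb R)$ it is the minor of size $i$ in the upper right corner. We use three known facts.

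**(A1)** ([Lu94]) For a reduced word $(i_1,\dots,i_m)$ of $w_0$, the map

$$(t_1,\dots,t_m)\mapsto x_{i_1}(t_1)\cdots x_{i_m}(t_m)$$

is injective on $\mathbb R_{>0}^m$. Its image $U_+$ does not depend on the word. It is a semigroup and contains $\exp(te)$ for $t>0$. Note that $\delta_a$ multiplies all the $t_k$ by $a$.

**(A2)** ([BZ01, Th. 5.8]) For an arbitrary word $(i_1,\dots,i_n)$, the function $\Delta_i(x_{i_1}(t_1)\cdots x_{i_n}(t_n))$ is a polynomial with nonnegative coefficients.

**(A3)** ([BZ97], [BZ01]) For a reduced word of $w_0$, this polynomial is the monomial $\prod_kt_k^{b_{ik}}$, where

$$b_{ik}=\omega_i(\sigma_{i_1}\cdots\sigma_{i_{k-1}}\alpha_{i_k}^\vee).$$

The argument of $\omega_i$ is a positive coroot, so for each $k$ some $b_{ik}$ is positive.

**Lemma A.1.** *There are constants $C>0$ and $n_i>0$ with $\nu=C\prod_i\Delta_i^{\,n_i}$ on $U_+$.*

**Proof.** The differential of $\chi$ is $\sum_in_i\omega_i$, where $n_i=\langle\alpha_i^\vee,h\rangle/\langle h,h\rangle$. These numbers are positive because $\alpha_i(h)=2$.

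Let $\dot w$ be a lift of $w$ to the simply connected group. Its square is central. For $u\in U_+$ write $\dot w^{-1}u\dot w=u_1\dot w\,l\,u_2$, with $u_1,u_2\in U$ and $l$ in the split torus. Then $\nu(u)=\chi(l)$, and

$$u\dot w=(\dot wu_1\dot w^{-1})\,\dot w^2\,l\,u_2 .$$

Apply this to a highest weight vector $v_i$. The first factor on the right is a lower unipotent element, so the coefficient of $v_i$ in $u\dot wv_i$ is $\pm l^{\omega_i}$. As $\dot wv_i$ is a lowest weight vector, $|l^{\omega_i}|$ is a constant multiple of $\Delta_i(u)$. Finally $\chi(l)=\prod_i|l^{\omega_i}|^{n_i}$. ∎
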